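\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm,mathtools,enumerate}
\usepackage[T1]{fontenc}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\PP}{\mathcal{P}}
\newcommand{\EE}{\mathcal{E}}
\newcommand{\CC}{\mathcal{C}}
\newcommand{\GG}{\mathcal{G}}
\newcommand{\GL}{\mathrm{GL}}
\renewcommand{\phi}{\varphi}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\numberwithin{equation}{section}

\begin{document}

\title{A Full Growth Livshits Theorem for Matrix Cocycles}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A matrix cocycle over a transitive Anosov diffeomorphism or flow is a coboundary if it is trivial along every closed orbit. We consider smooth cocycles which are trivial along an arbitrary set of closed orbits of full exponential growth rate. In the flow case, we prove that such a cocycle is the parallel transport of a smooth flat connection with virtually solvable holonomy group. No fiber bunching is assumed, and the orbits may be counted with any H\"older weight. For geodesic flows of negatively curved manifolds of dimension at least three, the converse also holds. A positive proportion Livshits theorem for matrix cocycles follows.
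\end{abstract}

\maketitle

\section{Introduction}

Let $f^t$ be a smooth transitive Anosov diffeomorphism or flow on a closed connected manifold $M$, where smooth always means $C^\infty$. By a \emph{cocycle} we mean a smooth lift $F^t$ of $f^t$ to automorphisms of a smooth real vector bundle $\EE\to M$ of rank $d$. It is a \emph{coboundary} if $\EE$ has a smooth invariant frame. For example, a smooth map $A:M\to\GL_d(\R)$ defines the cocycle $F(x,v)=(f(x),A(x)v)$ over a diffeomorphism, and this is a coboundary when $A=(U\circ f)U^{-1}$ for some smooth $U$.

Write $P$ for the set of closed orbits, $\ell(\gamma)$ for the length of $\gamma\in P$, and
\[ Q\coloneqq\{\gamma\in P \mid F^{\ell(\gamma)} \text{ is the identity on the fibers over }\gamma\}. \]
A coboundary has $Q=P$. The converse was proved, in the H\"older category, by Livshits \cite{Liv} for real-valued cocycles and by Kalinin \cite{Kal} for matrix cocycles. Dilsavor and Marshall Reber \cite{DMR} showed that in the real-valued case it is enough for $Q$ to have positive upper density, under a nonintegrability assumption for flows. Their theorem is an ingredient in the smooth rigidity theorem of \cite{GRH2}.

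We will show that a smooth matrix cocycle is rigid as soon as $Q$ fails to be exponentially rare. It need not be a coboundary, but the only remaining obstruction is a representation of the fundamental group with virtually solvable image.

For a H\"older function $\psi:M\to\R$, let $\ell_\psi(\gamma)$ be its sum or integral along $\gamma$, and let $\PP(\psi)$ be its topological pressure. This is the exponential growth rate of the sum of the weights $\exp(\ell_\psi(\gamma))$ over all closed orbits of a given approximate length. Let $Q(n)$ and $Q(T,\Delta)$ consist of the $\gamma\in Q$ with $\ell(\gamma)=n$ and with $\ell(\gamma)\in(T,T+\Delta]$, respectively, and use the same notation for $P$.

\begin{theorem}\label{thm:diffeo}
Let $F$ be a smooth cocycle over a transitive Anosov diffeomorphism. Suppose that for some H\"older function $\psi$,
\[ \limsup_{n\to\infty}\frac1n\log\sum_{\gamma\in Q(n)}\exp(\ell_\psi(\gamma))=\PP(\psi). \]
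Then $F$ preserves a smooth flat connection on $\EE$ whose holonomy group is virtually solvable.
\end{theorem}

\begin{theorem}\label{thm:flow}
Let $F^t$ be a smooth cocycle over a transitive Anosov flow. Suppose that for some H\"older function $\psi$ and some $\Delta>0$,
\[ \limsup_{T\to\infty}\frac1T\log\sum_{\gamma\in Q(T,\Delta)}\exp(\ell_\psi(\gamma))=\PP(\psi). \]
Then $F^t$ is the parallel transport along orbits of a smooth flat connection on $\EE$ whose holonomy group is virtually solvable.
\end{theorem}

For the rank one cocycle $\exp(\int_0^t\phi\circ f^s\,ds)$, the conclusion says that $\phi$ is a closed one-form evaluated on the generator of the flow. Under a positive proportion hypothesis, the holonomy group becomes finite.

\begin{corollary}\label{cor:density}
Let $F^t$ be a smooth cocycle over a weak mixing transitive Anosov flow, and suppose that
\[ \alpha\coloneqq\limsup_{T\to\infty}\frac{|Q(0,T)|}{|P(0,T)|}>0. \]
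Then $1/\alpha$ is an integer, and $F^t$ lifts to a coboundary on a regular cover of degree $1/\alpha$. In particular, $F^t$ is a coboundary if $\alpha>1/2$.
\end{corollary}

Livshits theorems for sets of density zero are known when the set consists of all orbits that lift to closed orbits in a prescribed cover. See Gogolev and Rodriguez Hertz \cite{GRH1} for the homology cover, Sharp \cite{Sh} for amenable covers, and Pollicott and Sharp \cite{PS} for any regular cover on which the flow is transitive. Cantrell and Reyes \cite{CR} prove related rigidity results for length functions on large sets of conjugacy classes. In Theorem \ref{thm:flow} no structure is imposed on $Q$, and the cover is part of the conclusion. The appearance of an amenable group follows the pattern of Kesten's theorem \cite{Kes} and its dynamical versions \cite{Sta,DS1,DS2}.

The following example shows why the strategy of \cite{Kal} is not available. Map the fundamental group of a closed hyperbolic surface of genus two onto a free group of rank two, and then onto the solvable group generated by
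\[ \begin{pmatrix}\lambda&0\\0&\lambda^{-1}\end{pmatrix},\qquad\begin{pmatrix}1&1\\0&1\end{pmatrix}. \]
This gives a flat cocycle over the geodesic flow, and $Q$ has full growth rate by \cite[Theorem 1.1]{DS1}. By taking $\lambda$ large, we obtain closed orbits with arbitrarily large Lyapunov exponents. Thus our hypothesis gives neither uniform subexponential growth nor fiber bunching.

We use smoothness in place of these properties. The main tool, Theorem \ref{thm:tight}, says that a smooth section stays in a compact family when it is magnified along most orbits of a set of full growth. The magnification is in the spirit of Furstenberg \cite{Fur}. The underlying alternative, that an invariant object is either smooth along unstable leaves or quantitatively far from smooth, comes from the work of Tsujii and Zhang \cite{TZ} on three-dimensional flows. The other main step, Proposition \ref{prop:interp}, is a sparse version of Journ\'e's lemma \cite{Jou}; its proof uses a rank bound like the one in the method of Bombieri and Pila \cite{BP}. Our arguments do not apply to H\"older cocycles, and they give no explicit size for the resulting gap in growth rates.

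For geodesic flows we obtain a characterization, as well as a geometric consequence that requires no pinching.

\begin{theorem}\label{thm:geod}
Let $f^t$ be the geodesic flow of a closed negatively curved manifold $N$ of dimension at least three, and let $h$ be its topological entropy.
\begin{enumerate}[(a)]
\item For a smooth cocycle over $f^t$, the set $Q$ has exponential growth rate $h$ if and only if the cocycle is the parallel transport of a flat connection with virtually solvable holonomy group.
\item If $\dim N\ne4,8$, then the closed geodesics with trivial Levi-Civita holonomy have exponential growth rate strictly less than $h$.
\end{enumerate}
\end{theorem}

\begin{proof}
One direction of (a) is Theorem \ref{thm:flow}. For the other, note that $\pi_1(SN)=\pi_1(N)$, and that the closed geodesics which lift to closed geodesics in an amenable regular cover have growth rate $h$ \cite{Rob}, \cite[Theorem 1.1]{DS1}. For (b), apply (a) to parallel transport on the bundle $\EE_v=v^\perp$. Its restriction to a fiber of $SN$ is the tangent bundle of a simply connected sphere which is not parallelizable, so it has no flat connection.
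\end{proof}

\section{Preliminaries}\label{sec:prelim}

Until Section \ref{sec:end}, $f^t$ is a flow. We subtract a constant from $\psi$ so that $\PP(\psi)=0$. The equilibrium state $\mu_\psi$ is ergodic, has full support, and has local product structure \cite{Hay}.

\subsection{Coding}
Take a Markov family of small rectangles \cite{Bow}. Its transition graph is irreducible. Let $m_0$ be a large multiple of the length of some closed path. Form a new graph whose vertices are the rectangles in the cyclic class where this path begins, and whose edges, called \emph{letters}, are the paths of length $m_0$. The associated shift $\sigma:\Sigma\to\Sigma$ is mixing and has a fixed point. All words are understood to be admissible. We write $w|t$ for the first $t$ letters of $w$, and $\omega^-,\omega^+$ for the past and future of $\omega\in\Sigma$. Every long closed path in the original graph can be written as $e_*w$, where $w$ is a word and $e_*$ is one of finitely many paths with length in $[m_0,2m_0)$. We treat $e_*$ as an additional letter.

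The measure $\mu_\psi$ comes from a Gibbs measure $\mu$ on $\Sigma$ \cite{PP2}. We have $\mu[ww']\asymp\mu[w]\mu[w']$, and $\mu[w]\asymp\exp(\ell_\psi(\gamma))$ if $\gamma$ is coded by $e_*w$. Conditional probabilities of admissible letters are bounded below. For two pasts ending at the same vertex, the ratios $\mu(w\mid\omega^-)/\mu(w\mid\tilde\omega^-)$ are bounded, and they tend to one uniformly in $w$ as the pasts approach each other.

Let $B=B^s\times B^u$ be the product of the closed unit balls of dimensions $\dim E^s$ and $\dim E^u$, with the maximum of the two norms. At each vertex choose a smooth transversal, identified with $B$, whose axes are tangent to $E^s$ and $E^u$ at a point of the rectangle. We call it a \emph{box}, project the rectangle to it along the flow, and trivialize $\EE$ over it. We choose the boxes small, the rectangles much smaller, and then $m_0$ large. By the usual graph transform estimates \cite[Section 6.2]{KH}, the Poincar\'e map of each letter $e$ has the cross form
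\[ (x,Y_e(x,y'))\longmapsto(X_e(x,y'),y'), \]
where $(X_e,Y_e):B\to\frac12B$ is smooth and $\frac12$-Lipschitz. Over this map, the cocycle is a smooth matrix function $A_e$.

A \emph{segment following} $w=e_1\cdots e_n$ is an orbit $z_t=(x_t,y_t)$, $0\le t\le n$, of the corresponding Poincar\'e maps. By the contraction principle in $\ell^\infty$, there is exactly one for each value of the \emph{cross coordinates} $(x_0,y_n)\in B$. The points $z_t$ are smooth functions of the cross coordinates, with $C^r$ bounds independent of $w$ and $t$. Two such segments satisfy
\begin{equation}\label{eq:cross}
|z_t-z_t'|\le\max\{2^{-t}|x_0-x_0'|,\ 2^{t-n}|y_n-y_n'|\}.
\end{equation}
We view the product $A_w=A_{e_n}\cdots A_{e_1}$ along the segment as a function on $B$. Infinite words give graphs $W^u(\omega^-)$ over $B^u$ and $W^s(\omega^+)$ over $B^s$. They lie in weak unstable and weak stable leaves, and they meet at the point $\pi(\omega)$ coded by $\omega$. We write $A^t(\omega)$ for the resulting cocycle over $\Sigma$.

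\subsection{Zooms}
Fix a word $a$ and a value of $x_0$, or fix a left-infinite word $a$. The segments following $a$ then form a \emph{plaque}, parametrized by their last unstable coordinate $y\in B^u$. Appending a word $w$ gives a new plaque. The old parameter is a function $h_w$ of the new one, and
\[ h_w=g_{w|1}\circ g_{w|2}\circ\dots\circ g_w, \]
where each $g_w$ accounts for one letter. We call this family of maps a \emph{forward zoom}. Reversing time gives \emph{backward zooms} on $B^s$. Starting with the cross coordinates of a finite word and adding a letter at both ends in each step gives a \emph{two-sided zoom} on $B$. In that case the words belong to the product of $\Sigma$ with its reverse, and $\mu$ stands for the product measure.

In all cases let $B'$ denote the domain. The maps $g_w:B'\to\frac12B'$ are $\frac12$-Lipschitz embeddings. They and their inverses have uniform $C^r$ bounds for every $r$.

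Suppose we are also given matrix functions $G_w$ on $B'$ which, together with their inverses, have uniform $C^r$ bounds. The \emph{transport} of a vector-valued function $v$ on $B'$ is defined by $v_\emptyset=v$ and
\[ v_{we}=G_{we}\cdot(v_w\circ g_{we}). \]
We will either take $G_w=I$, or take a forward or backward zoom and let $G_w$ be the matrix of a fixed smooth cocycle. Throughout, $K\ge2$ bounds the norms of $A_e^{\pm1}$, $G_w^{\pm1}$ and $Dg_w^{-1}$.

\begin{lemma}\label{lem:cover}
For each type of zoom there is a word $w_*$ with the following property. For every $w$ and every $z\in h_{ww_*}(B')$, there is an infinite continuation $\omega$ of $w$ such that $z\in h_{w(\omega|j)}(B')$ for all $j$.
\end{lemma}

\begin{proof}
Choose $\omega_0$ such that $\pi(\omega_0)$ is an interior point of its rectangle. The weak stable foliation is continuous, so the graphs $W^s(\omega^+)$ through the points of this rectangle fill a neighborhood of $W^s(\omega_0^+)$ in the box. If $w_*$ is a long initial word of $\omega_0^+$, then by \eqref{eq:cross} every segment following $w_*$ starts in this neighborhood. This proves the forward case. The backward case is symmetric, and together they give the two-sided case.
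\end{proof}

The next lemma is a standard inequality of Lasota--Yorke type.

\begin{lemma}\label{lem:LY}
For each $r\ge1$ there is a norm $\|\cdot\|_r$, equivalent to the $C^r$ norm and dominating $\|\cdot\|_\infty$, such that $v'=G\cdot(v\circ g)$ satisfies
\[ \|v'\|_r\le\theta_r\|v\|_r+2\|v'\|_\infty,\qquad\theta_r\coloneqq K2^{1-r}, \]
for all $g$ and $G$ with the above bounds.
\end{lemma}

\begin{proof}
The term of $D^rv'$ containing $D^rv$ is bounded by $K2^{-r}\|D^rv\|_\infty$. The other terms involve lower derivatives of $v$ on $g(B')$ only. Since $v=(G^{-1}v')\circ g^{-1}$ there, they are $O(\|v'\|_{C^{r-1}})$. By interpolation they are at most $\frac12\|D^rv'\|_\infty+\frac12C_r\|v'\|_\infty$ for some $C_r$. Hence $\|D^rv'\|_\infty\le\theta_r\|D^rv\|_\infty+C_r\|v'\|_\infty$, and we take $\|v\|_r=\|v\|_\infty+C_r^{-1}\|D^rv\|_\infty$.
\end{proof}

\subsection{Thick sets}
Limits in $n$ are taken along a sequence, which we refine when needed. Sets $S_n$ of words of length $n$ are \emph{thick} if $\mu(S_n)=e^{-o(n)}$. A family of functions depending on $n$, and possibly on other parameters, is \emph{moderate} if there are constants $C$ and $C_r$ such that
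\[ \|v\|_{C^r}\le C_re^{Cn}\quad\text{for all }r. \]
Here $C$ does not depend on $r$. By the Leibniz rule, the functions $A_w^{\pm1}$ with $|w|=O(n)$ are moderate, and the same holds for any smooth cocycle.

By the large deviation estimate for $\mu$ \cite{Kif}, the words whose empirical measures lie outside a given neighborhood of $\mu$ have exponentially small total measure. Thus, after removing a proportion $o(1)$ of a thick set, its words equidistribute uniformly. We also need a conditional statement.

\begin{lemma}\label{lem:entropy}
Let $S_n$ be thick. Choose $w$ with law $\mu(\cdot\mid S_n)$, and choose $t$ independently and uniformly in $\{0,\dots,n-1\}$. For fixed $m$, the expected total variation distance between the law of the next $m$ letters given $w|t$ and the corresponding conditional law for $\mu$ tends to zero.
\end{lemma}

\begin{proof}
The relative entropy of $\mu(\cdot\mid S_n)$ with respect to $\mu$ is $-\log\mu(S_n)=o(n)$. By the chain rule, the expected relative entropies of the conditional laws in question have sum over $t\le n-m$ at most $m$ times this. Apply Pinsker's inequality.
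\end{proof}

\section{Proofs of the main theorems}

Assume the hypothesis of Theorem \ref{thm:flow}. The closed orbits which meet the boundaries of the rectangles lie in a proper closed invariant set, on which $\psi$ has negative pressure, so we may ignore them. The other orbits in $Q(T,\Delta)$ are coded by paths $e_*w$ with $|w|\asymp T$. By the pigeonhole principle, there are a letter $e_*$ and thick sets $S_n$ such that
\begin{equation}\label{eq:hyp}
A_{e_*w}=I\text{ along the periodic segment following }e_*w,\qquad w\in S_n.
\end{equation}
We may assume that the words of $S_n$ equidistribute uniformly.

The following theorem concerns arbitrary thick sets. It is proved in Section \ref{sec:tight}.

\begin{theorem}\label{thm:tight}
Let $S_n$ be thick. For each $n$, take a zoom, a function $v$, and points $z_w\in h_w(B')$ for $w\in S_n$. Assume that $v$ is moderate and that $|v(z_w)|\ge e^{-Cn}$. Choose $w$ and $t$ as in Lemma \ref{lem:entropy}, and put $v_t=v_{w|t}$ and $z_t=h_{w|t}^{-1}(z_w)$. Then for every $r$, the random variables
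\[ \|v_t\|_{C^r}/|v_t(z_t)| \]
are tight as $n\to\infty$.
\end{theorem}

We use it through two consequences.

\begin{corollary}\label{cor:remez}
Given a moderate family of functions and $\epsilon,R>0$, there is $\delta>0$ such that the following holds for large $n$, for every zoom and every $v$ in the family. Outside a set of words $w$ of length $n$ with measure at most $e^{-\delta n}$, for every $z\in h_w(B')$ there is $t\le\epsilon n$ such that
\[ \|v\circ h_{w|t}\|_{C^1}\le n\,(|v(z)|+e^{-Rn}). \]
\end{corollary}

\begin{proof}
Otherwise there is a sequence of zooms and functions for which the exceptional words form thick sets. For each such word choose a point $z_w$ at which the conclusion fails. This contradicts Theorem \ref{thm:tight} for the function $(v,e^{-Rn})$ with $G_w=I$.
\end{proof}

\begin{corollary}\label{cor:limit}
In Theorem \ref{thm:tight}, suppose that the zooms are forward and that $G_w$ comes from a fixed smooth cocycle. Extend $w$ to a point $\bar w\in\Sigma$. Along a subsequence, $(\sigma^t\bar w,v_t/\|v_t\|_\infty)$ converges in law to a pair $(\omega,v)$, where $v$ is a smooth section over $W^u(\omega^-)$, such that:
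\begin{enumerate}[(i)]
\item $\omega$ has law $\mu$, and $v(\pi\omega)\ne0$ almost surely;
\item the law is unchanged when $\omega$ is shifted and $v$ is transported and normalized;
\item given $(\omega^-,v)$, the future $\omega^+$ has law $\mu(\cdot\mid\omega^-)$.
\end{enumerate}
The same holds jointly for finitely many functions.
\end{corollary}

\begin{proof}
Tightness gives a limit with $v$ smooth and $v(\pi\omega)\neq0$, and equidistribution gives the law of $\omega$. Replacing $t$ by $t+1$ changes the law by $O(1/n)$. By \eqref{eq:cross}, the transport at time $t$ is uniformly close to the transport over the corresponding graph $W^u$ when $t$ is large. Normalized transport is continuous at pairs with $v(\pi\omega)\ne0$, so (ii) follows. Since $v_t$ depends only on $w|t$, Lemma \ref{lem:entropy} gives (iii).
\end{proof}

\subsection{Vanishing of the Lyapunov exponents}

\begin{lemma}\label{lem:box}
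After passing to thick subsets of $S_n$, we have $\sup_B\|A_w^{\pm1}\|=e^{o(n)}$ uniformly for $w\in S_n$.
\end{lemma}

\begin{proof}
Fix a small $\epsilon>0$ and write $w=bcb'$ with $|b|=|b'|=\lfloor\epsilon n\rfloor$. By \eqref{eq:hyp}, we have $\|A_c^{\pm1}\|\le K^{2\epsilon n+1}$ along the periodic segment. For each $c$, apply Corollary \ref{cor:remez} to $(A_c,A_c^{-1})$ and the two-sided zoom from $c$. Outside an exponentially small set of words $w$, we obtain $\|A_c^{\pm1}\|\le K^{3\epsilon n}$ along \emph{every} segment following $w$. Hence $\sup_B\|A_w^{\pm1}\|\le K^{5\epsilon n}$. Now let $\epsilon$ tend to zero slowly.
\end{proof}

\begin{proposition}\label{prop:exp}
All Lyapunov exponents of the cocycle with respect to $\mu$ are zero.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:box} and equidistribution, $\int\log|\det A|\,d\mu=0$. It is therefore enough to rule out a positive exponent. Suppose there is one. For every $\omega\in\Sigma$ put
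\[ E(\omega)\coloneqq\Big\{u\in\R^d\ \Big|\ \limsup_{t\to\infty}\tfrac1t\log|A^t(\omega)u|\le0\Big\}. \]
For almost every $\omega$, this is a proper subspace, and the cocycle induced on $\R^d/E$ has only positive exponents.

We use Ruelle's perturbation theorem \cite[Theorem 4.1]{Rue}. It says that if a Lyapunov regular sequence of bounded matrices with bounded inverses is perturbed by at most $\eta2^{-t}$ in its $t$-th term, then for small $\eta$ the exponents are unchanged, and the Oseledets filtration converges to the original one as $\eta\to0$. By \eqref{eq:cross}, for almost every $\omega$,
\begin{equation}\label{eq:ruelle}
E(\omega_i)\to E(\omega)\quad\text{whenever }\omega_i\to\omega\text{ and }\omega_i^+=\omega^+.
\end{equation}

Consider pasts $\omega^-$ such that $E(\omega)\ne\R^d$ for almost every future. Call a smooth section $\xi$ of $\Lambda^j\R^d$ over such a graph $W^u(\omega^-)$ \emph{slow} if its values are decomposable, if $\xi(\pi\omega)\in\Lambda^jE(\omega)$ for almost every future, and if $\xi(\pi\omega)\ne0$ for some future. The last condition then holds for a set of futures of positive measure. Slow sections exist for $j=0$ but not for $j=d$. Let $j$ be the largest degree for which one exists, and let $\xi$ be such a section.

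Choose a constant vector $u$ such that $\xi'=\xi\wedge u$ is nonzero at some $\pi(\omega)$. After transport along a suitable word, both $\xi$ and $\xi'$ vanish nowhere on the plaque, and the plaque lies at the initial vertex of $S_n$. Apply Corollary \ref{cor:limit} to the two sections, and call the limit $(\omega,\zeta,\zeta')$. The values of $\zeta$ and $\zeta'$ at $\pi(\omega)$ represent subspaces $V\subset V'$ of dimensions $j$ and $j+1$.

The pair $(\omega^-,\zeta)$ is almost surely a uniform limit of transports of $\xi$. There are countably many such transports, and each takes its values in $\Lambda^jE$ outside a null set of futures. By \eqref{eq:ruelle}, $V\subset E(\omega)$ almost surely.

By Lemma \ref{lem:box}, the values of $\xi$ and $\xi'$ change in norm by factors $e^{o(n)}$ along the words of $S_n$. Hence the logarithm of the one-step expansion of the line $V'/V$ has mean zero in the limit. If $V'\not\subset E(\omega)$, its Birkhoff averages have a positive limit, because the distance from a vector to $V$ is at least its distance to $E$. So the invariant event $V'\subset E(\omega)$ has positive probability.

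Let $q(\omega^-,\zeta')$ be the $\mu(\cdot\mid\omega^-)$-measure of the futures for which $\zeta'(\pi\omega)\in\Lambda^{j+1}E(\omega)$. By (iii) and invariance, the value of $q$ after $t$ steps is the conditional probability of this event given $t$ more letters. It converges to $0$ or $1$ by the martingale theorem. Stationarity now gives $q\in\{0,1\}$ almost surely. With positive probability $q=1$, and then $\zeta'$ is slow. This contradicts the choice of $j$.
\end{proof}

For a segment following $e_*w$, with $w\in S_n$, let $\phi_{m,t}\ge0$ be the logarithm of the larger of the norms of the product from time $t$ to $t+m$ and its inverse. Equidistribution and Proposition \ref{prop:exp} give, uniformly in the segment,
\begin{equation}\label{eq:phi}
\lim_{m\to\infty}\limsup_{n\to\infty}\frac1{mn}\sum_t\phi_{m,t}=0.
\end{equation}
The logarithm of the norm of any subproduct, or of its inverse, is at most $\frac1m\sum_t\phi_{m,t}+O(m)$. With the Leibniz rule, this shows that
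\begin{equation}\label{eq:subexp}
\|A_{w'}^{\pm1}\|_{C^1}\le e^{o(n)}\quad\text{for all subwords }w'\text{ of }e_*w.
\end{equation}

\subsection{An approximate local solution}\label{sec:approx}
Fix a small $\epsilon>0$ and put
\[ k=\lfloor\epsilon n\rfloor,\qquad k'=\lfloor k/(10\log_2K)\rfloor,\qquad\kappa=2^{-k/2},\qquad\beta=2^{-n/5}. \]
We call a quantity \emph{negligible} if it is at most $C^k\beta$ for large $n$, with $C$ independent of $\epsilon$. Only finitely many such constants will occur, so for small $\epsilon$ all negligible quantities tend to zero.

Write $e_*w=acb$ with $|c|=k$ and $|a|,|b|\ge n/3$. We fix the following letters: all of $c$, the $k'$ letters on each side of $c$, and the first and last $\lfloor n/4\rfloor$ letters of $e_*w$. By the Gibbs property and averaging, we can fix them so that the set $\GG$ of remaining pairs $(a,b)$ with $w\in S_n$ is thick. This means that it has measure $e^{-o(n)}$ for the product $\mu\times\mu$ on the free parts of $a$ and $b$.

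The periodic segments for $(a,b)\in\GG$ have cross coordinates within $O(2^{-n/4})$ of a single point $(\bar x,\bar y)$. From now on, $(x,y)\in B$ denotes the cross coordinates of the word $c$. The segments following $ac$ with first stable coordinate $\bar x$ form a graph $\Gamma_a\subset B$ over $B^u$. The segments following $cb$ with last unstable coordinate $\bar y$ form a graph $\Gamma_b$ over $B^s$. By \eqref{eq:cross}, these graphs have slope at most $2^{-k}$. They meet in one point $z_{ab}=(x_{ab},y_{ab})$. Define moderate functions
\[ u_a(y)=A_a\ \text{ on }\Gamma_a,\qquad u_b(x)=A_{cb}^{-1}\ \text{ on }\Gamma_b. \]
Both are frames of $\EE$ at the beginning of $c$. By \eqref{eq:hyp} and \eqref{eq:subexp},
\begin{equation}\label{eq:match}
|u_a(y_{ab})-u_b(x_{ab})|\le\beta\qquad\text{for }(a,b)\in\GG.
\end{equation}

Suppose $v_a$ is any moderate family of functions on the graphs $\Gamma_a$. After deleting an exponentially small set of pairs, we have
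\begin{equation}\label{eq:bern}
|Dv_a(y)|\le2^{k/4}\big(|v_a(y_{ab})|+\beta\big)\qquad\text{if }|y-y_{ab}|\le2^{-k/4}.
\end{equation}
Indeed, for each $a$, zoom through the $k'$ fixed letters of $b$, and then apply Corollary \ref{cor:remez} to the free part of $b$ with $t\le k'$. The total zoom has at most $2k'$ steps. Its inverse has derivative at most $K^{2k'}\le2^{k/5}$, and its image contains the ball of radius $\frac12K^{-2k'}$ about $y_{ab}$. This gives \eqref{eq:bern}. The same statement holds for functions on the graphs $\Gamma_b$.

\begin{proposition}\label{prop:interp}
There are a moderate matrix function $U$ on $B$ and a thick subset of $\GG$ on which $U(z_{ab})-u_a(y_{ab})$ is negligible.
\end{proposition}

\begin{proof}
We treat the matrix entries one after another. It suffices to prove the following claim.

\emph{Let $r_a$ and $r_b$ be moderate scalar functions on $\Gamma_a$ and $\Gamma_b$, and let $\rho\ge\beta/\kappa$. Suppose that $|r_a-r_b|\le\beta$ and $|r_a|\le\rho$ at $z_{ab}$ for a thick set of pairs. Then there is a moderate function $U$ such that $|r_a-U|\le\kappa^{1/2}\rho$ at $z_{ab}$ for a thick subset.}

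Indeed, subtracting $U$ from both families preserves the bound on their difference. Starting from $\rho=e^n$, a bounded number of applications brings $\rho$ below $\beta/\kappa$.

To prove the claim we perform Gaussian elimination. At step $j$ we have a moderate function $U^j$, with $U^0=0$, and a thick set $\GG_j$. Let $r^j_a=r_a-U^j$ on $\Gamma_a$, let $r^j_b=r_b-U^j$ on $\Gamma_b$, and write $r^j(a,b)=r^j_a(y_{ab})$. We assume inductively that $r^j=O(\rho)$ on $\GG_j$. Implied constants may depend on $j$ but not on $n$.

If $|r^j|\le\kappa^{1/2}\rho$ on half of $\GG_j$ by measure, the claim is proved. Otherwise, since there are only $O(n)$ dyadic ranges to consider, we may shrink $\GG_j$ so that
\[ \rho_j\le|r^j|\le2\rho_j\text{ on }\GG_j,\qquad\text{where }\rho_j\ge\kappa^{1/2}\rho. \]
We may also assume that \eqref{eq:bern} holds on $\GG_j$ for both $r_a^j$ and $r_b^j$. By two applications of the Cauchy--Schwarz inequality, there is $(a_j,b_j)\in\GG_j$ for which
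\[ \GG_{j+1}\coloneqq\{(a,b)\in\GG_j\mid(a,b_j),(a_j,b)\in\GG_j\} \]
has measure at least the fourth power of the measure of $\GG_j$. So $\GG_{j+1}$ is thick. Define the moderate function
\[ U^{j+1}(x,y)=U^j(x,y)+\frac{r^j_{b_j}(x)\,r^j_{a_j}(y)}{r^j(a_j,b_j)}. \]
For $(a,b)\in\GG_{j+1}$, the distances $|x_{ab}-x_{ab_j}|$ and $|y_{ab}-y_{a_jb}|$ are at most $2^{1-k}$. Thus \eqref{eq:bern} at the pairs $(a,b_j)$ and $(a_j,b)$, together with $\beta\le\kappa\rho$, gives
\begin{equation}\label{eq:elim}
r^{j+1}(a,b)=r^j(a,b)-\frac{r^j(a,b_j)\,r^j(a_j,b)}{r^j(a_j,b_j)}+O(\kappa\rho).
\end{equation}
In particular $r^{j+1}=O(\rho)$, and the induction continues.

Suppose it continues for $N$ steps. By construction $(a_i,b_l)\in\GG_{\min(i,l)}$ for $0\le i,l<N$, so \eqref{eq:elim} yields
\[ r^0(a_i,b_l)=\sum_{j\le\min(i,l)}\frac{r^j(a_i,b_j)\,r^j(a_j,b_l)}{r^j(a_j,b_j)}+O(\kappa\rho). \]
The matrix defined by the sum is the product of a lower triangular, a diagonal, and an upper triangular matrix. The triangular factors have diagonal entries $1$ and all entries at most $2$ in absolute value. The diagonal factor has entries $r^j(a_j,b_j)$. Hence, for large $n$, the least singular value of $(r^0(a_i,b_l))$ is at least $c_N\kappa^{1/2}\rho$ for some $c_N>0$.

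On the other hand, let $(0,y_l)$ be the point of $\Gamma_{b_l}$ over $x=0$. By \eqref{eq:bern}, $r^0(a_i,b_l)=r_{a_i}(y_l)+O(\kappa\rho)$. The points $y_l$ lie in a ball of radius $O(2^{-k'})$, since the words $b_l$ have the same first $k'$ letters. The functions $r_a$ are moderate, so on this ball they are within $\beta$ of their Taylor polynomials of some degree independent of $n$ and $N$. The matrix is therefore within $O(\kappa\rho)$ of one whose rank is bounded independently of $n$ and $N$. For $N$ larger than this bound we have a contradiction. The induction must stop after a bounded number of steps, which proves the claim.
\end{proof}

We replace $\GG$ by this thick subset. By \eqref{eq:match} and \eqref{eq:bern}, we may assume that the restrictions of $U-u_a$ to $\Gamma_a$ and of $U-u_b$ to $\Gamma_b$ are negligible at $z_{ab}$, together with their first derivatives.

\subsection{The flat connection}
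The connections on $\EE$ for which $F^t$ is parallel transport along orbits are the sections of a smooth affine bundle $\CC\to M$. It is modeled on the $\mathrm{End}(\EE)$-valued one-forms which vanish on the flow direction, and $F^t$ acts on it smoothly. Over a box we represent a connection by a matrix-valued one-form $\tau$, so that a frame $u$ is parallel when $du=\tau u$. The action is affine in $\tau$, so it is a smooth linear cocycle acting on the vectors $(1,\tau)$.

By Proposition \ref{prop:exp}, the linear part of this action is hyperbolic at $\mu_\psi$-almost every point. The restriction of a form to $E^u$ decays exponentially in forward time, and its restriction to $E^s$ decays exponentially in backward time. Fix a smooth section $\nabla^0$ of $\CC$. Almost everywhere, we can then define an invariant measurable section by
\[ \nabla|_{E^u}=\lim_{t\to\infty}(F^t_*\nabla^0)|_{E^u},\qquad\nabla|_{E^s}=\lim_{t\to\infty}(F^{-t}_*\nabla^0)|_{E^s}. \]
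We will show that $\nabla$ is smooth and flat.

There is a finite-time version of $\nabla$ along the segment following $acb$ with cross coordinates $(\bar x,\bar y)$. Let $T^u_t$ be the image at time $t$ of the $y$-direction at the beginning of the segment, and let $T^s_t$ be the preimage of the $x$-direction at the end. These spaces are uniformly transverse. Let $\tau^{ab}_t$ be the orbit in $\CC$ over this segment whose form vanishes on $T^u$ at the beginning and on $T^s$ at the end. At the beginning of $c$ it equals $du_a\,u_a^{-1}$ on the tangent space to $\Gamma_a$, and $du_b\,u_b^{-1}$ on the tangent space to $\Gamma_b$. Section \ref{sec:approx} and \eqref{eq:subexp} therefore show that
\begin{equation}\label{eq:dU}
dU-\tau^{ab}U\ \text{ is negligible at }z_{ab}\qquad\text{for }(a,b)\in\GG.
\end{equation}
Passing between the cross coordinates of $c$ and the box coordinates, or transporting for $O(k)$ steps, preserves negligibility.

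\begin{lemma}\label{lem:bounded}
For every $\eta>0$ there is $L$ such that, for large $n$ and $(a,b)\in\GG$, we have $|\tau_t^{ab}|\le L$ for all but $\eta n$ values of $t$.
\end{lemma}

\begin{proof}
Let $p_t$ be the norm of $\tau^{ab}_t$ on $T^u_t$, so that $p_0=0$. By \eqref{eq:cross},
\[ p_{t+m}\le2^{-m}e^{2\phi_{m,t}}p_t+C_m. \]
For $q_t=\log^+(p_t/2C_m)$, this implies
\[ q_{t+m}-q_t\le2\phi_{m,t}-(m-1)(\log2)\mathbf 1_{\{q_t\ge m\}}. \]
The sum over $t$ of the left side is bounded below independently of $n$. By \eqref{eq:phi}, the proportion of $t$ with $q_t\ge m$ is small if $m$ is large. Reverse time to treat $T^s_t$.
\end{proof}

\begin{lemma}\label{lem:leaves}
For $\mu_\psi$-almost every $p$, the section $\nabla$ agrees with a smooth section $\nabla^u$ on the weak unstable leaf of $p$, almost everywhere for the leafwise measure. Likewise, it agrees with a smooth section $\nabla^s$ on the weak stable leaf.
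\end{lemma}

\begin{proof}
Fix $a$ for which the words $b$ with $(a,b)\in\GG$ form a thick set. The form $dU\,u_a^{-1}$ defines a section of $\CC$ over $\Gamma_a$. It is moderate in box coordinates as well, because the derivative of the cross coordinates with respect to the box coordinates is made of blocks of a product of $k$ Jacobian matrices. Transport this section through $c$ and the $k'$ fixed letters of $b$, and call the result $\hat\tau$.

The words formed by the next $k$ letters of the words $b$ form a thick set. For each one choose a corresponding $b$, and use the point $z_{ab}$ to apply Theorem \ref{thm:tight} to $v=(1,\hat\tau)$. By \eqref{eq:dU}, the value of the transported section along this orbit differs negligibly from $\tau^{ab}$. So Lemma \ref{lem:bounded} shows that $|v_t(z_t)|$ is tight, and hence so is $\|v_t\|_\infty$. In the limit given by Corollary \ref{cor:limit}, the first coordinate is therefore nonzero. Dividing by it, we get a stationary pair $(\omega,\tau)$, where $\tau$ is a smooth section of $\CC$ over $W^u(\omega^-)$.

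The difference $\tau(\pi\omega)-\nabla(\pi\omega)$ is stationary under the linear part of the action. Its restriction to $E^u$ tends to zero, and its restriction to $E^s$ tends to infinity unless it vanishes. The difference is thus zero almost surely. By Corollary \ref{cor:limit}(iii), for almost every past there is a smooth section which equals $\nabla$ for almost every future.

The boundaries of the rectangles are null sets, so this proves the assertion on a leafwise neighborhood of almost every point. Invariance and Poincar\'e recurrence extend it to the whole leaf. The local smooth sections agree on overlaps because the leafwise measures have full support. For stable leaves, reverse time and use $dU\,u_b^{-1}$.
\end{proof}

\begin{lemma}\label{lem:smooth}
The section $\nabla$ agrees almost everywhere with a smooth invariant connection.
\end{lemma}

\begin{proof}
Parametrize small strong unstable discs by the leafwise exponential map, and trivialize $\CC$ over them with uniform bounds. Choose $T$ so that $f^{-T}$ is $\frac12$-Lipschitz in these charts. Lemma \ref{lem:LY} applies to the action of $F^T$. Let $r$ be so large that $\theta_r\le\frac14$, and let $N(p)=\|(1,\nabla^u)\|_r$ on the disc centered at $p$. This is finite almost everywhere.

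Fix $\eta>0$. Choose finitely many product neighborhoods such that every strong unstable ball of radius $\eta$ meets all the local weak stable leaves of one of them. In each neighborhood, choose a positive measure family of local weak stable leaves on which $\nabla^s$ is uniformly bounded, and let $C(\eta)$ be a common bound. For almost every $p$ we have $\nabla^u=\nabla=\nabla^s$ at almost every point of the strong unstable leaf of $p$. By the local product structure, each ball of radius $\eta$ in that leaf contains a point where $|\nabla^u|\le C(\eta)$.

Consequently the supremum of $|\nabla^u|$ on the disc at $p$ is at most $C(\eta)+O(\eta N(p))$. Taking $\eta$ small in terms of $r$, Lemma \ref{lem:LY} gives
\[ N(f^Tp)\le\tfrac12N(p)+C \]
almost everywhere. By Poincar\'e recurrence, $N\le2C$ almost everywhere. So $\nabla^u$ has uniform $C^r$ bounds for every $r$, and the same is true of $\nabla^s$. Derivatives along the flow are controlled by invariance.

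By the local product structure and Fubini's theorem, almost every pair of nearby points is joined by a short unstable path and a short weak stable path, with $\nabla^u=\nabla=\nabla^s$ at the three corners. Thus $\nabla$ agrees almost everywhere with a Lipschitz section. By density, this section is uniformly smooth along all strong unstable and all weak stable leaves. Journ\'e's lemma \cite{Jou} says that a function which is uniformly smooth along two transverse continuous foliations with uniformly smooth leaves is smooth. This finishes the proof.
\end{proof}

\begin{proposition}\label{prop:flat}
The connection $\nabla$ is flat.
\end{proposition}

\begin{proof}
The difference $\tau^{ab}-\nabla$ is transported linearly. It is bounded on $T^u$ at the beginning of $a$ and on $T^s$ at the end of $b$. By \eqref{eq:cross} and \eqref{eq:subexp}, it is at most $e^{o(n)}2^{-n/3}$ at the beginning of $c$.

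Let $\tau$ be the form of $\nabla$ in the cross coordinates of $c$. By \eqref{eq:dU}, the moderate form $H=dU-\tau U$ is negligible at $z_{ab}$ for all $(a,b)\in\GG$. Apply \eqref{eq:bern} to the coefficients of $H$ along both families of graphs. For some pair in $\GG$, all first derivatives of $H$ are then negligible at $z_{ab}$. Now
\[ dH-\tau\wedge H=-(d\tau-\tau\wedge\tau)U, \]
and $\|U(z_{ab})^{-1}\|\le e^{o(n)}$. So the curvature of $\nabla$ along the box is negligible at this point. By invariance it is negligible at all $k$ points of the segment following $c$.

Since the words of $S_n$ equidistribute, the closed invariant set of $\omega$ for which this curvature vanishes at $\pi(\omega)$ has $\mu$-measure at least $\epsilon$. By ergodicity and full support, it is all of $\Sigma$. Finally, in a flow box trivialized by $F^t$, the form of an invariant section of $\CC$ is pulled back from the transversal. Hence $\nabla$ is flat on $M$.
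\end{proof}

\subsection{Proof of Theorems \ref{thm:diffeo} and \ref{thm:flow}}\label{sec:end}

\begin{proof}[Proof of Theorem \ref{thm:flow}]
It remains to show that the holonomy group of $\nabla$ is virtually solvable. It is a finitely generated linear group, so by the Tits alternative \cite{Tits} it is enough to show that it is amenable. We include the argument because the lifted flow need not be transitive, as is assumed in \cite{Sta,DS2}.

Change to parallel trivializations over the boxes. The matrices $A_e$ are now constant, and \eqref{eq:hyp} says that $A_w=A_{e_*}^{-1}$ for all $w\in S_n$. Choose a vertex with a loop $e_0$ of length one. Let $\Lambda$ be the group generated by the matrices $A_w$ for all loops $w$ at this vertex.

We first check that $\Lambda$ has finite index in the holonomy group. Let $\widehat M$ be the connected cover of $M$ associated with the preimage of $\Lambda$ in $\pi_1(M)$. We can lift the boxes to $\widehat M$ so that every letter joins the chosen lifts. The orbits through the lifted rectangles then form a compact invariant set $Z$. Each rectangle is the closure of its interior, so closed orbits in the interior of $Z$ are dense in $Z$. Their weak stable and weak unstable leaves lie in $Z$. Thus $Z$ is saturated by both foliations, hence open, and $\widehat M=Z$ is compact.

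Let $\Lambda_m$ be generated by the matrices $A_w^{-1}A_{w'}$, where $w$ and $w'$ are loops of length $m$. Appending $e_0$ shows that these groups increase with $m$; let $\Lambda_\infty$ be their union. With $s=A_{e_0}$, we have $s^{-1}\Lambda_\infty s\subset\Lambda_\infty$, and $A_w\in s^{|w|}\Lambda_\infty$ for every loop $w$. So the increasing union $\bigcup_js^j\Lambda_\infty s^{-j}$ is normal in $\Lambda$ with cyclic quotient.

Suppose that $\Lambda$ is not amenable. Then some $\Lambda_m$ is not amenable. Let $\nu$ be the average of the Dirac masses at $A_w$ over the loops of length $m$, and regard $\GL_d(\R)$ as a discrete group. By Kesten's theorem \cite{Kes}, a symmetric probability measure whose support generates a nonamenable group has norm less than one as a convolution operator on $\ell^2$. Applied to $\check\nu*\nu$, this shows that right convolution by $\nu$ has norm $\vartheta<1$.

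Let $p_n(\omega^-)\in\ell^2$ be the law of $A_w$ when a word $w$ of length $n$ is chosen according to $\mu(\cdot\mid\omega^-)$. Let $N_n$ be the supremum of $\|p_n(\omega^-)\|_2$ over all pasts. We have
\[ p_{n+L}(\omega^-)=\sum_{|w|=L}\mu(w\mid\omega^-)\,p_n(\omega^-w)*\delta_{A_w}. \]
Consider the words $w=w_1w_2e_0^j$, where $w_1$ is one connecting word of a fixed length and $w_2$ ranges over the loops of length $m$. Their conditional probabilities are bounded below. If $j$ is large, the functions $p_n(\omega^-w)$ for these words agree pointwise up to a factor $\vartheta^{-1/2}$. Give each of these words an equal share of a small total mass $c>0$. That part of the sum has norm at most $c\vartheta^{1/2}N_n$, and the rest has norm at most $(1-c)N_n$. Hence $N_n$ decays exponentially. This contradicts $N_n\ge C^{-1}\mu(S_n)=e^{-o(n)}$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:diffeo}]
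Suspend $f$ and $F$ with constant roof one, and choose a H\"older function on the suspension whose integral over the segment above $x$ is $\psi(x)$. The weights and the pressure are unchanged, so Theorem \ref{thm:flow} applies with $\Delta=1$. The connection it provides is invariant. Restrict it to the section $M$.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:density}]
Theorem \ref{thm:flow} applies with $\psi=0$. Let $G$ be the holonomy group. A finite quotient $G'$ defines a connected finite cover, on which the flow is again transitive and weak mixing. By the Chebotarev theorem \cite{PP1}, the closed orbits which are trivial in $G'$ have density $1/|G'|$. Hence $|G'|\le1/\alpha$. Finitely generated linear groups are residually finite by Malcev's theorem, so $G$ is finite. Taking $G'=G$ gives $\alpha=1/|G|$. On the corresponding cover the bundle has a parallel frame, and this frame is invariant.
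\end{proof}

\section{Proof of Theorem \ref{thm:tight}}\label{sec:tight}

Fix a large $r$ and put $R_t=\|v_t\|_r$ and $\theta=\theta_r$. By Lemma \ref{lem:LY},
\begin{equation}\label{eq:steps}
R_{t+1}\le3KR_t,\qquad|v_{t+1}(z_{t+1})|\ge K^{-1}|v_t(z_t)|.
\end{equation}
So $R_t/|v_t(z_t)|$ grows by at most a factor $3K^2$ in one step. We will show that, with high probability, it was bounded at some recent time.

Call $t$ a \emph{drop} if $R_{t+1}\le2\theta R_t$. If $w\in S_n$ has $N$ drops, then
\[ K^{-n}e^{-Cn}\le|v_n(z_n)|\le R_n\le(3K)^n(2\theta)^NC_re^{Cn}. \]
Since $2\theta=K2^{2-r}$, there is $C_1$ independent of $r$ such that, for large $n$,
\begin{equation}\label{eq:drops}
N\le C_1n/r.
\end{equation}
If $t$ is not a drop, then Lemma \ref{lem:LY} gives $R_{t+1}\le4\|v_{t+1}\|_\infty$.

Let $m$ be the length of the word $w_*$ from Lemma \ref{lem:cover}, and put $c=\frac14(2\theta/K)^m$. Call a time $s$ \emph{good} if there are a point $\zeta\in B'$ and an infinite continuation $\omega$ of $w|s$ such that
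\[ |v_s(\zeta)|\ge cR_s\quad\text{and}\quad h_{w|s}(\zeta)\in h_{(w|s)(\omega|j)}(B')\ \text{ for all }j. \]
This property depends only on $w|s$. Suppose that $w_*$ occurs immediately after time $s$ and that there is no drop in $[s,s+m)$. Then
\[ \|v_{s+m}\|_\infty\ge\tfrac14R_{s+m}\ge\tfrac14(2\theta)^mR_s. \]
Pulling back a point where this supremum is attained and using Lemma \ref{lem:cover}, we see that $s$ is good.

The function $v_s$ has Lipschitz constant $O(R_s)$. We can therefore choose $m_1$, depending on $r$, so that $v_s$ varies by at most $cR_s/2$ on sets of diameter $2^{1-m_1}$. At each good time fix a choice of $\zeta$ and $\omega$, depending only on $w|s$. Call the time \emph{successful} if the next $m_1$ letters of $w$ are $\omega|m_1$. In that case $|z_s-\zeta|\le2^{1-m_1}$, and so
\begin{equation}\label{eq:success}
R_s/|v_s(z_s)|\le2/c.
\end{equation}
Under $\mu$, a good time is successful with conditional probability at least some $p>0$ depending on $r$.

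Now fix a large $L$ and consider the window $[t-L,t]$. There is $\lambda>0$, depending only on the shift, such that under $\mu$ the word $w_*$ occurs at least $\lambda L$ times in the window, with conditional probability tending to one as $L\to\infty$. Also under $\mu$, the conditional probability that the window contains at least $\lambda L/2$ good times but no successful time is at most $(1-p)^{\lambda L/(2m_1)-1}$. To see this, examine successive good times which are at least $m_1$ apart. Both estimates are uniform in $w|(t-L)$. By Lemma \ref{lem:entropy}, they also hold for $\mu(\cdot\mid S_n)$ and random $t$, up to errors which tend to zero as $n\to\infty$.

By \eqref{eq:drops} and Markov's inequality, the window has at most $\lambda L/(2m)$ drops, except with probability $O(1/r)$. If it has so few drops and contains $\lambda L$ occurrences of $w_*$, then it contains at least $\lambda L/2$ good times. Combining these estimates with \eqref{eq:steps} and \eqref{eq:success}, we obtain
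\[ \limsup_{L\to\infty}\ \limsup_{n\to\infty}\ \mathbb P\left(\frac{R_t}{|v_t(z_t)|}>\frac2c\,(3K^2)^L\right)=O(1/r), \]
with an implied constant independent of $r$. For fixed $r_0$, the $C^{r_0}$ norm is bounded by a multiple of $\|\cdot\|_r$ for every $r\ge r_0$. Letting $r\to\infty$ proves tightness for the $C^{r_0}$ norm. \qed

\end{document}
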